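\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbf{R}}
\newcommand{\tr}{\tilde r}
\newcommand{\hh}{\tilde h}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title{Peakon-antipeakon interactions and peakon resolution in the Degasperis--Procesi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a peakon of the Degasperis--Procesi equation meets an antipeakon, a shock forms and the isospectral description of the motion ends. In this paper we follow the solution through all such events. It is shown that every entropy solution with initial data in $L^2\cap L^\infty$ resolves, uniformly on the line as $t\to\infty$, into a train of peakons and antipeakons with convergent speeds. No smallness, smoothness or sign condition is imposed. The main tool is a bounded interaction functional which increases along the inviscid flow. As an application we classify multipeakons with any number of masses, without a non-resonance assumption. A collision lies ahead if and only if some peakon is to the left of some antipeakon. If none lies ahead, the spectrum is real and simple. Otherwise the solution undergoes finitely many collisions and emerges with fewer waves than it started with.
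\end{abstract}

\section{Introduction}

The family of wave equations
\begin{equation*}
m_t+m_xu+bmu_x=0,\qquad m=u-u_{xx},
\end{equation*}
has two well-known integrable members, the Camassa--Holm (CH) equation ($b=2$) and the Degasperis--Procesi (DP) equation ($b=3$) \cite{DP,DHH}. The latter can be written as
\begin{equation}\label{eq:DP}
u_t+\partial_x\bigl(\tfrac12u^2+P\bigr)=0,\qquad P=\tfrac32(1-\partial_x^2)^{-1}u^2=\tfrac34e^{-|x|}*u^2 .
\end{equation}
In this form it makes sense for discontinuous $u$, and Coclite and Karlsen \cite{CK} showed that an entropy condition selects a unique global solution.

The \emph{multipeakon}
\begin{equation}\label{eq:ansatz}
u(x,t)=\sum_{k=1}^n m_k(t)e^{-|x-x_k(t)|},\qquad x_1<\dots<x_n,\quad m_k\ne0,
\end{equation}
is a weak solution of \eqref{eq:DP} when its positions $x_k$ and \emph{masses} $m_k$ satisfy
\begin{equation}\label{eq:ODE}
\dot x_k=\sum_{i}m_ie^{-|x_k-x_i|},\qquad
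\dot m_k=2m_k\sum_{i}m_i\sgn(x_k-x_i)e^{-|x_k-x_i|}.
\end{equation}
A term with $m_k>0$ is a peakon and one with $m_k<0$ is an antipeakon. A \emph{collision} occurs when two positions merge in finite time.

For masses of one sign, Lundmark and Szmigielski \cite{LS} solved \eqref{eq:ODE} by an inverse spectral method and found that the peakons scatter with distinct speeds. For $n=2$ and opposite signs, Lundmark \cite{L} showed that a collision produces a \emph{shockpeakon}. Szmigielski and Zhou \cite{SZ1} classified the case $n=3$ by the signs of the masses. They determined which sign patterns lead to collisions, assuming for the existence of a collision that no two eigenvalues of the associated spectral problem sum to zero. They also related the signs to the location of the spectrum. In \cite{SZ2} they proved, for every $n$, that masses collide only in pairs and that each collision creates a shock. For solutions in $H^s$, $s>5/2$, a class which excludes peakons, Luo, Ye and Yin \cite{LYY} have recently shown that breaking occurs exactly when a positive value of $m$ lies to the left of a negative one. This is the DP analogue of McKean's theorem \cite{McK}.

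These results stop at the first breaking time. The large time results known to us for \eqref{eq:DP} on the line impose sign conditions on $m$ that prevent breaking. They include orbital stability of peakons \cite{LL,KM} and asymptotic stability near a peakon for $m\ge0$ \cite{M}. Soliton resolution has been studied for smooth solutions of the DP equation with linear dispersion \cite{ZWF}, and the asymptotics of periodic entropy solutions in \cite{CK2}. For conservative solutions of the CH equation, Eckhardt and Teschl \cite{ET} proved resolution into peakons by using a self-adjoint isospectral problem. The DP spectral problem is not self-adjoint, and shocks destroy its constants of motion.

Our main result, Theorem \ref{thm:main}, is that nevertheless \emph{every} entropy solution with data in $L^2\cap L^\infty$ behaves like
\begin{equation*}
u(x,t)\sim\sum_j c_je^{-|x-\xi_j(t)|},\qquad \dot\xi_j\to c_j,\qquad t\to\infty,
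\end{equation*}
uniformly in $x$. The proof uses no spectral theory. It rests on a two-point functional which pairs a quadratic conserved density with a cubic one. The idea of comparing the motion of two densities comes from the work of Tao \cite{T} and Dodson \cite{D} on generalized KdV equations, and the use of rigid limit solutions from Martel and Merle \cite{MM}. The functions $r,\tr$ out of which our densities are built are those of Lin and Liu \cite{LL}, and their evolution equation \eqref{eq:rt} appears in \cite{LYY}. The functional \eqref{eq:I} and its monotonicity are, to our knowledge, new.

Section \ref{sec:entropy} collects local conservation laws and bounds that are uniform in time. Section \ref{sec:functional} is devoted to the interaction functional, and Section \ref{sec:resolution} to the resolution theorem. In Section \ref{sec:spectrum} we extend the signature lemma of \cite{SZ1} to all $n$. In Section \ref{sec:class} we do the same for the classification, remove the non-resonance assumption (Theorem \ref{thm:class}), and describe the outcome of the collisions (Theorem \ref{thm:after}).

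\section{Local conservation laws and entropy solutions}\label{sec:entropy}

For real $u\in L^2\cap L^\infty$ define
\begin{equation*}
w=(2+\partial_x)^{-1}u,\quad r=3w-u,\quad h=(1+\partial_x)^{-1}r^2,\quad
\ell=(1+\partial_x)^{-1}\bigl(3rh-\tfrac23r^3\bigr),
\end{equation*}
where $(a+\partial_x)^{-1}F(x)=\int_{-\infty}^xe^{a(y-x)}F(y)\,dy$. A tilde denotes the mirror image of a quantity. Thus $\tilde u=u$ and
\begin{equation*}
\tilde w(x)=\int_x^\infty e^{2(x-y)}u(y)\,dy,\qquad \tr=3\tilde w-u,\qquad \hh(x)=\int_x^\infty e^{x-y}\tr(y)^2\,dy,
\end{equation*}
and so on. Equation \eqref{eq:DP} is invariant under $(x,t)\mapsto(-x,-t)$. Hence each identity for the inviscid flow has a mirror image, in which tildes are interchanged and both $\partial_x$ and $\partial_t$ change sign. We will often use
\begin{equation}\label{eq:space}
3w=u+r,\qquad 3w_x=u_x+r_x=u-2r,\qquad h_x=r^2-h,\qquad h\ge0 .
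\end{equation}
For the peakon $u=ce^{-|x|}$ we have $r=h=0$ on $x<0$, while
\begin{equation}\label{eq:peakonrh}
r=2ce^{-x}(1-e^{-x}),\qquad h=\tfrac43c^2e^{-x}(1-e^{-x})^3,\qquad x>0 .
\end{equation}

Put $v=(4-\partial_x^2)^{-1}u$. Then $r=2v-3v_x+v_{xx}$ and $\tr=2v+3v_x+v_{xx}$, so
\begin{equation}\label{eq:LL}
\tr^2-r^2=(12v^2+6v_x^2)_x .
\end{equation}
The \emph{energy} is $E=\int r^2dx=\int\tr^2dx$. Both maps $u\mapsto r$ and $u\mapsto\tr$ are Fourier multipliers of modulus between $\frac12$ and $1$. In particular $\frac14\|u\|_2^2\le E\le\|u\|_2^2$.

\begin{lemma}\label{lem:laws}
Let $u\in H^\infty(\R)$ and let $\partial_t$ be the derivative along the vector field \eqref{eq:DP}. Set
\begin{align*}
f&=ur^2+\tfrac13r^3+(u+r)h,\qquad \kappa=r^2(3u+2r),\\
g&=\tfrac34r^2(2u+r)^2+\tfrac34h\bigl[3\hh+(u+\tr)^2+3(u+r)^2\bigr].
\end{align*}
Then
\begin{gather}
r_t+ur_x=-ur+\tfrac12r^2+\tfrac32h,\label{eq:rt}\\
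h_t+uh_x=-uh-\tfrac13r^3+\ell,\label{eq:ht}\\
(r^2)_t+f_x=0,\qquad \kappa_t+g_x=0,\label{eq:cons}\\
(\tr^3)_t+\bigl(u\tr^3+\tfrac14\tr^4\bigr)_x=2u\tr^3+\tfrac12\tr^4-\tfrac92\hh\tr^2 .\label{eq:r3}
\end{gather}
\end{lemma}

\begin{proof}
Let $\alpha=(1+\partial_x)^{-1}u^2$. Since $(1+\partial_x)(3w^2)=u^2-r^2$, we have $\alpha=h+3w^2$. Moreover
\begin{equation*}
P=\tfrac34(\alpha+\tilde\alpha),\qquad P_x=\tfrac34(\tilde\alpha-\alpha),\qquad \tfrac12u^2+P=\tfrac13(4-\partial_x^2)P .
\end{equation*}
Hence
\begin{equation}\label{eq:wt}
v_t=-\tfrac13P_x,\qquad w_t=(2-\partial_x)v_t=\tfrac34\alpha-\tfrac14\tilde\alpha-\tfrac12u^2 .
\end{equation}
Therefore $r_t+ur_x=3w_t+3uw_x+P_x=\frac32\alpha+\frac32u^2-6uw$, which is \eqref{eq:rt}. Combining it with $u_x=u-2r-r_x$ gives
\begin{equation}\label{eq:rp}
(r^p)_t+\Bigl(ur^p+\frac{r^{p+1}}{p+1}\Bigr)_x=(1-p)ur^p+\Bigl(\frac p2-2\Bigr)r^{p+1}+\frac{3p}2hr^{p-1}.
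\end{equation}
The mirror image of the case $p=3$ is \eqref{eq:r3}. For $p=2$ the right side equals $-((u+r)h)_x$, which proves the first law in \eqref{eq:cons}. The case $p=2$ can also be written as
\begin{equation*}
(r^2)_t=-(1+\partial_x)\bigl(ur^2+\tfrac13r^3\bigr)+3rh-\tfrac23r^3,
\end{equation*}
and applying $(1+\partial_x)^{-1}$ yields \eqref{eq:ht}.

Finally, $3u^2P_x=(P^2-P_x^2)_x$, so $u^3$ is conserved with flux $\frac34u^4+\frac94\alpha\tilde\alpha$. By \eqref{eq:space}, $\kappa=u^3-9(w^3)_x$. Its flux is therefore
\begin{equation*}
\tfrac34u^4+\tfrac94\alpha\tilde\alpha+27w^2w_t=\tfrac34(u^2-9w^2)^2+\tfrac94h(\tilde\alpha+9w^2)=g.\qedhere
\end{equation*}
\end{proof}

\begin{definition}
An \emph{entropy solution} with data $u_0\in L^2\cap L^\infty$ is a function $u\in C([0,\infty);L^1_{\rm loc})\cap L^\infty_{\rm loc}([0,\infty);L^2\cap L^\infty)$ with $u(0)=u_0$ such that
\begin{equation*}
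\eta(u)_t+q(u)_x+\eta'(u)P_x\le0
\end{equation*}
in distributions for every convex $\eta\in C^2$, where $q'(u)=u\eta'(u)$.
\end{definition}

We follow the construction in \cite{CK}, but need bounds that do not grow with time. Choose $u_0^\nu\in C_c^\infty$ converging to $u_0$ in $L^2$ as $\nu\to0$, with $L^2$ and $L^\infty$ norms not exceeding those of $u_0$. By \cite[Section 2]{CK}, the equation
\begin{equation}\label{eq:visc}
u_t+\partial_x\bigl(\tfrac12u^2+P\bigr)=\nu u_{xx}
\end{equation}
has a global solution $u^\nu$ with these data, continuous in time with values in every $H^s$. From now on $K$ and $C$ denote constants depending only on $\|u_0\|_2$ and $\|u_0\|_\infty$.

\begin{proposition}\label{prop:bounds}
The entropy solution $u$ exists, is unique, and is the limit of $u^\nu$ in $C_{\rm loc}((0,\infty);L^1_{\rm loc})$. Both $u$ and $u^\nu$ satisfy, for all $t>0$,
\begin{equation}\label{eq:bounds}
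\|u(t)\|_2\le2\|u_0\|_2,\qquad \|u(t)\|_\infty\le K,\qquad u_x\le t^{-1}+2K .
\end{equation}
Moreover $\nu\int_0^\infty\|u^\nu_x\|_2^2\,dt\le C$, and there are finite measures $\mu,\tilde\mu\ge0$ on $\R\times(0,\infty)$ such that $u$ satisfies
\begin{equation}\label{eq:balance}
(r^2)_t+f_x=-\mu,\qquad(\tr^2)_t+\tilde f_x=-\tilde\mu .
\end{equation}
\end{proposition}

\begin{proof}
For solutions of \eqref{eq:visc}, Lemma \ref{lem:laws} gives
\begin{equation*}
(r^2)_t+f_x=\nu(r^2)_{xx}-2\nu r_x^2,
\end{equation*}
and likewise for $\tr$. Thus $E(t)+2\nu\int_0^t\|r_x\|_2^2=E(0)$. This proves the $L^2$ bound and the bound on the dissipation. Since $|P_x|\le P\le3\|u_0\|_2^2$, the maximum principle bounds $\|u^\nu(t)\|_\infty$ for $t\le1$.

Let $K_T=\sup_{t\le T}\|u^\nu(t)\|_\infty$. The slope $p=u^\nu_x$ satisfies
\begin{equation}\label{eq:slope}
p_t+up_x+p^2-\nu p_{xx}=\tfrac32u^2-P\le\tfrac32K_T^2,
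\end{equation}
so $p\le t^{-1}+2K_T$ by comparison. If $F'\le\Lambda$, then on one side of any point $x_0$ we have $|F(x)|\ge|F(x_0)|-\Lambda|x-x_0|$, whence $\|F\|_\infty^3\le3\Lambda\|F\|_2^2$. Therefore
\begin{equation*}
\|u^\nu(t)\|_\infty^3\le12(1+2K_T)\|u_0\|_2^2,\qquad 1\le t\le T .
\end{equation*}
It follows that $K_T$ is bounded independently of $T$ and $\nu$.

The bounds \eqref{eq:bounds} control the local variation in $x$ for $t>0$, and the equation then gives equicontinuity in time with values in $L^1_{\rm loc}$. A subsequence therefore converges. The limit satisfies the entropy inequalities, \eqref{eq:bounds} and \eqref{eq:balance}, where $\mu$ and $\tilde\mu$ are weak limits of $2\nu r_x^2$ and $2\nu\tr_x^2$. As $t\to0$ we have $u(t)\rightharpoonup u_0$ and $E(u(t))\le E(u_0)$, so $u(t)\to u_0$ in $L^2$.

For two entropy solutions, Kruzhkov's doubling of variables \cite{Kr} gives
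\begin{equation*}
|u_1-u_2|_t+\tfrac12\bigl(|u_1-u_2|(u_1+u_2)\bigr)_x\le|(P_1-P_2)_x|\le\tfrac34e^{-|x|}*|u_1^2-u_2^2| .
\end{equation*}
Integrating against $e^{-|x|/2}$ and applying Gronwall's inequality proves uniqueness.
\end{proof}

\section{The interaction functional}\label{sec:functional}

For a peakon of speed $c$ the ratio $\int\kappa\,dx/\int r^2dx$ equals $2c$. The double integral in the following definition thus measures how far the faster waves have moved to the right of the slower ones. The single integral is a correction that makes the derivative nonnegative. Let
\begin{equation}\label{eq:I}
I(u)=\iint_{x<y}\bigl[r^2(x)\tilde\kappa(y)-\kappa(x)\tr^2(y)\bigr]\,dx\,dy-\int\bigl(h\tr^3-\hh r^3\bigr)\,dx .
\end{equation}
We write $F\simeq G$ when $\int(F+\tilde F)\,dx=\int(G+\tilde G)\,dx$.

\begin{lemma}\label{lem:dI}
Under the assumptions of Lemma \ref{lem:laws}, $\partial_tI=\int(L+\tilde L)\,dx$, where
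\begin{equation*}
\begin{split}
L={}&h\tr^2\bigl(\tfrac54\tr^2-2r\tr+\tfrac32r^2\bigr)+h\hh\bigl(\tfrac{15}4\tr^2-\tfrac32u\tr+\tfrac32u^2\bigr)\\
&-\ell\tr^3+r^2\tr^2\bigl(\tfrac12\tr^2-\tfrac13r\tr\bigr).
\end{split}
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:cons} and its mirror image, the double integral has derivative $\int(Y_1+\tilde Y_1)$ with $Y_1=g\tr^2-f\tilde\kappa$. Expanding,
\begin{equation*}
\begin{split}
Y_1={}&r^2\tr^2\bigl[2u(r-\tr)+\tfrac34r^2-\tfrac23r\tr\bigr]+\tfrac94h\hh\tr^2\\
&+h\tr^2\bigl[\tfrac32ur-\tfrac12u\tr+\tfrac34\tr^2-2r\tr+\tfrac94r^2\bigr].
\end{split}
\end{equation*}
The first term is $\simeq r^2\tr^2(\frac34\tr^2-\frac23r\tr)$.

By \eqref{eq:ht}, \eqref{eq:r3} and one integration by parts, $\partial_t\int h\tr^3=\int Y_2$, where
\begin{equation*}
Y_2=uh\tr^3+\tfrac14h\tr^4-\tfrac92h\hh\tr^2+\ell\tr^3+r^2\tr^2\bigl(\tfrac14\tr^2-\tfrac13r\tr\bigr).
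\end{equation*}
The mirror identity is $\partial_t\int\hh r^3=-\int\tilde Y_2$. Hence $\partial_tI$ is the integral of $Y_1-Y_2$ plus its mirror image, and
\begin{equation*}
\begin{split}
Y_1-Y_2\simeq{}&h\tr^2\bigl[\tfrac32u(r-\tr)+\tfrac12\tr^2-2r\tr+\tfrac94r^2\bigr]+\tfrac{27}4h\hh\tr^2\\
&-\ell\tr^3+r^2\tr^2\bigl(\tfrac12\tr^2-\tfrac13r\tr\bigr).
\end{split}
\end{equation*}

To remove the term containing $u(r-\tr)$, put $\Phi=9(\tilde w^2-w^2)=(\tr-r)(2u+r+\tr)$. By \eqref{eq:space},
\begin{equation*}
\Phi_x=-4u^2+2u(r+\tr)+4(r^2+\tr^2),\qquad (h\hh)_x=r^2\hh-h\tr^2 .
\end{equation*}
Thus $Y_3=h\tr^2\Phi+h\hh(2u^2-2u\tr-4\tr^2)$ satisfies $Y_3+\tilde Y_3=-(h\hh\Phi)_x$, so $Y_3\simeq0$. Adding $\frac34Y_3$ to the expression for $Y_1-Y_2$ gives $L$.
\end{proof}

The quantity which controls the interactions is
\begin{equation*}
\mathcal N(u)=\int h\hh\,(r^2+\tr^2)\,dx .
\end{equation*}
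By \eqref{eq:peakonrh} it vanishes on a single peakon.

\begin{lemma}\label{lem:positive}
For all $u\in H^\infty(\R)$, $\int(L+\tilde L)\,dx\ge\frac14\mathcal N(u)$.
\end{lemma}

\begin{proof}
From $(h\hh^2)_x=r^2\hh^2+h\hh^2-2h\hh\tr^2$ we get $4h\hh\tr^2\simeq2h\hh^2+2h^2\tr^2$. Since
\begin{equation*}
\tfrac{15}4\tr^2-\tfrac32u\tr+\tfrac32u^2=\tfrac32\bigl(u-\tfrac12\tr\bigr)^2+\bigl(\tfrac14-\tfrac78+4\bigr)\tr^2,
\end{equation*}
it follows that $L\simeq L_1+L_2+L_3$, where
\begin{align*}
L_1&=h\,Q(\tr^2,\hh)-\ell\tr^3,\qquad Q(a,b)=\tfrac54a^2-\tfrac78ab+2b^2,\\
L_2&=\tr^2\bigl[2h^2-hr\bigl(2\tr-\tfrac32r\bigr)+\tfrac12r^2\tr^2-\tfrac13r^3\tr\bigr],\\
L_3&=h\hh\bigl[\tfrac14\tr^2+\tfrac32\bigl(u-\tfrac12\tr\bigr)^2\bigr].
\end{align*}
Clearly $\int(L_3+\tilde L_3)\ge\frac14\mathcal N(u)$. It remains to show that the other two contributions are nonnegative.

\medskip\noindent{\bf Claim I.} $\int(L_1+\tilde L_1)\,dx\ge0$.

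For $x<y$ set
\begin{equation*}
(a_1,b_1)=\tr(y)\bigl(r^2(x),h(x)\bigr),\qquad(a_2,b_2)=r(x)\bigl(\tr^2(y),\hh(y)\bigr).
\end{equation*}
In $L_1$, write the factors $h$ and $\ell$ as the integrals that define them, and do the same in $\tilde L_1$. This gives
\begin{equation*}
\int(L_1+\tilde L_1)=\iint_{x<y}e^{x-y}\Bigl[Q(a_1,b_1)+Q(a_2,b_2)+\tfrac43a_1a_2-3(a_1b_2+a_2b_1)\Bigr]dx\,dy .
\end{equation*}
With $a_\pm=(a_1\pm a_2)/\sqrt2$ and $b_\pm=(b_1\pm b_2)/\sqrt2$, the bracket equals
\begin{equation*}
\bigl(\tfrac{23}{12}a_+^2-\tfrac{31}8a_+b_++2b_+^2\bigr)+\bigl(\tfrac7{12}a_-^2+\tfrac{17}8a_-b_-+2b_-^2\bigr).
\end{equation*}
Both forms are positive definite, because $\frac{961}{64}<\frac{46}3$ and $\frac{289}{64}<\frac{14}3$.

\medskip\noindent{\bf Claim II.} $L_2+\tilde L_2\ge0$ pointwise.

If $r\tr\le0$, every monomial in $L_2$ and $\tilde L_2$ is nonnegative. Otherwise, since the sum is even in $(r,\tr)$ and mirror symmetric, we may assume $0<r\le\tr$. Minimizing over $h,\hh\ge0$ gives
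\begin{equation*}
L_2+\tilde L_2\ge\tfrac18r^2\tr^2\Bigl[4r^2+4\tr^2-\tfrac{16}3r\tr-\bigl(2\tr-\tfrac32r\bigr)^2-\bigl(2r-\tfrac32\tr\bigr)_+^2\Bigr].
\end{equation*}
As $(2r-\frac32\tr)_+\le\frac12r$, the bracket is at least $\frac32r^2+\frac23r\tr>0$.
\end{proof}

Shocks can decrease $I$, but only at a rate controlled by the energy they dissipate.

\begin{theorem}[Interaction estimate]\label{thm:morawetz}
Every entropy solution satisfies
\begin{equation*}
\int_0^\infty\mathcal N(u(t))\,dt\le C .
\end{equation*}
\end{theorem}

\begin{proof}
The functional $I$ is a finite sum of terms $\iint\Theta(x-y)F(x)G(y)\,dx\,dy$. Here $\Theta$ is bounded, and each of $F,G$ is a product of two or three factors taken from $u,r,\tr$. These factors depend linearly on $u$, boundedly in both $L^2$ and $L^\infty$. Under \eqref{eq:bounds}, H\"older's inequality therefore gives
\begin{equation*}
\|F\|_1\le C,\qquad\|F'(u)[\phi]\|_1\le C\|\phi\|_2,\qquad\|F''(u)[\phi,\phi]\|_1\le C\|\phi\|_2^2,
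\end{equation*}
and the same for $G$. Hence $|I(u)|\le C$ and $|I''(u)[\phi,\phi]|\le C\|\phi\|_2^2$.

Differentiating the identity $I(u(\cdot+a))=I(u)$ twice in $a$ shows that $I'(u)[u_{xx}]=-I''(u)[u_x,u_x]$. By Lemmas \ref{lem:dI} and \ref{lem:positive}, solutions of \eqref{eq:visc} thus satisfy
\begin{equation*}
\frac d{dt}I(u^\nu)\ge\tfrac14\mathcal N(u^\nu)-C\nu\|u^\nu_x\|_2^2 .
\end{equation*}
Proposition \ref{prop:bounds} now gives $\int_0^\infty\mathcal N(u^\nu)\,dt\le C$, and Fatou's lemma completes the proof.
\end{proof}

\section{Peakon resolution}\label{sec:resolution}

Throughout this section $u$ is an entropy solution. We first determine what can be seen in a bounded window at late times.

\begin{lemma}\label{lem:limit}
Let $t_i\to\infty$ and $y_i\in\R$. A subsequence of $u(x+y_i,t+t_i)$ converges, locally uniformly on $\R^2$, to $ce^{-|x-\xi-ct|}$ for some $c,\xi\in\R$. The value $c=0$ is allowed.
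\end{lemma}

\begin{proof}
By \eqref{eq:bounds} and the equation, a subsequence converges in $C_{\rm loc}(\R;L^1_{\rm loc})$ to a bounded weak solution $U$, defined for all $t\in\R$, with $U(t)\in L^2$ and $U_x\le2K$. In this proof $r,h,P$, etc.\ are formed from $U$. Theorem \ref{thm:morawetz}, Fatou's lemma and continuity in time give $\mathcal N(U(t))=0$ for every $t$.

\medskip\noindent{\bf Claim I.} If $U(t)\ne0$, then $U(t)=\bigl(c-s\sgn(x-\xi)\bigr)e^{-|x-\xi|}$ with $s\ge0$.

On an interval where $r=0$ we have $w_x=w$ and $U=3w$, so $U$ is a multiple of $e^x$. Likewise $U$ is a multiple of $e^{-x}$ on an interval where $\tr=0$. In particular neither $r$ nor $\tr$ vanishes identically. Let $x_-=\inf\operatorname{supp}r$ and $x_+=\sup\operatorname{supp}\tr$. Then $h>0$ on $(x_-,\infty)$ and $\hh>0$ on $(-\infty,x_+)$, so $x_-<x_+$ would imply $\mathcal N(U(t))>0$.

Hence $x_+\le x_-$, and both are finite. We have $U=ae^x$ for $x<x_-$ and $U=be^{-x}$ for $x>x_+$. These intervals cannot overlap, since $U(t)\ne0$. So $x_-=x_+=\xi$, and $s\ge0$ follows from $U_x\le2K$.

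\medskip\noindent{\bf Claim II.} If $U\not\equiv0$, then $s=0$, $c$ is constant and $\dot\xi=c$ for all $t\in\R$.

Let $J$ be a maximal open interval on which $U(t)\ne0$. The nonzero distribution $U-U_{xx}$ is supported at $\xi(t)$ and is continuous in $t$. Hence $\xi$, and then $a,b,c,s$, are continuous on $J$. Write $U_-=ae^\xi=c+s$ and $U_+=be^{-\xi}=c-s$. Direct integration gives
\begin{equation*}
\tfrac12U^2+P=\begin{cases}\frac14(3U_-^2+U_+^2)e^{x-\xi},&x<\xi,\\[2pt] \frac14(U_-^2+3U_+^2)e^{\xi-x},&x>\xi.\end{cases}
\end{equation*}
By \eqref{eq:DP}, $\int U\,dx=2c$ is constant and
\begin{equation*}
\dot a=-\tfrac14(3U_-^2+U_+^2)e^{-\xi},\qquad\dot b=\tfrac14(U_-^2+3U_+^2)e^{\xi}.
\end{equation*}
Since $ab=c^2-s^2$, we obtain $\frac d{dt}s^2=-2s^3$. So either $s\equiv0$ or $s=1/(t-t_0)$ on $J$. Differentiating $a=ce^{-\xi}$ in the first case, and $ae^\xi+be^{-\xi}=2c$ in the second, gives $\dot\xi=c$. (This is the single shockpeakon of \cite{L}.) As $s$ is bounded, $U(t)$ would have a nonzero limit at any finite endpoint of $J$. Thus $J=\R$, which excludes $s=1/(t-t_0)$.

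\medskip
Finally, the translates of $u$ satisfy a common one-sided Lipschitz bound in $x$, and their limit is Lipschitz. Convergence in $C_{\rm loc}(\R;L^1_{\rm loc})$ therefore implies locally uniform convergence.
\end{proof}

To follow individual waves we use $v=(4-\partial_x^2)^{-1}u$, as in \cite{LL}. A \emph{crest} at time $t$ is a point $X$ with $v_x(X,t)=0$, and its \emph{height} is $\gamma=6v(X,t)$. For $u=ce^{-|x|}$ with $c\ne0$ we have $v=c(\frac13e^{-|x|}-\frac16e^{-2|x|})$. The only crest is then $X=0$, and its height is $c$.

\begin{lemma}\label{lem:crest}
Fix $\delta>0$. The following hold as $t\to\infty$, uniformly over the crests $X$ at time $t$ with $|\gamma|\ge\delta$.
\begin{enumerate}
\item[(1)] $u(X+y,t+\tau)-\gamma e^{-|y-\gamma\tau|}\to0$ locally uniformly in $(y,\tau)$.
\item[(2)] For large $t$, the zero set of $v_x$ in a neighbourhood of $(X,t)$ of fixed size is a Lipschitz graph $x=X(t)$. Along it $\dot X-\gamma\to0$ outside a null set of times.
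\item[(3)] The distance from $X$ to any other crest at time $t$ tends to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:limit} along any sequence of such crests. The functions $v$, $v_x$ and $P$ converge locally uniformly together with $u$. The limit is therefore a peakon with its crest at the origin and with height $\lim\gamma$. This proves (1).

By \eqref{eq:wt}, $v_x$ is Lipschitz, with $v_{xx}=4v-u$ and $v_{xt}=\frac12u^2-\frac13P$. By (1), these derivatives are arbitrarily close to $-\gamma/3$ and $\gamma^2/3$ in a sufficiently small neighbourhood of $(X,t)$, once $t$ is large. So $v_x$ is strictly monotone in $x$ there, and its zero set is a graph whose difference quotients are close to $\gamma$. This proves (2). Item (3) follows from (1) and (2), because a peakon has only one crest.
\end{proof}

The heights could still drift over long time intervals. A second use of the interaction estimate rules this out.

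\begin{lemma}\label{lem:drift}
For each $\delta>0$ there are $T_\delta$ and a nonincreasing function $\theta_\delta(t)\to0$ with the following property. If $X(t)$, $T_\delta\le t_1\le t\le t_2$, is a continuous curve of crests with $|\gamma(t)|\ge\delta$, then
\begin{equation*}
|\gamma(t_2)-\gamma(t_1)|\le\theta_\delta(t_1).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $(-\infty,-2]$ and $\chi=0$ on $[-1,\infty)$. Set
\begin{equation*}
E_-(t)=\int\chi(x-X(t))\,r^2\,dx,\qquad E_+(t)=\int\chi(X(t)-x)\,\tr^2\,dx .
\end{equation*}
Integrating \eqref{eq:LL} over $(X,\infty)$ gives
\begin{equation*}
E=\tfrac13\gamma^2+\int_{-\infty}^Xr^2\,dx+\int_X^\infty\tr^2\,dx .
\end{equation*}
By Lemma \ref{lem:crest}(1), $r$ tends to zero on $[X-2,X]$ and $\tr$ tends to zero on $[X,X+2]$. Thus, uniformly over the crests considered,
\begin{equation}\label{eq:height}
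\tfrac13\gamma(t)^2=E(t)-E_-(t)-E_+(t)+o(1),\qquad t\to\infty .
\end{equation}

Now integrate \eqref{eq:balance} against $\chi(x-X(t))$. This is legitimate because $X$ is Lipschitz and $r^2,f$ are bounded in $L^1(\R)$. Since $|f|+|\dot X|r^2\le C(r^2+h)$, we obtain
\begin{equation*}
|E_-(t_2)-E_-(t_1)|\le\mu(\{t\ge t_1\})+C\int_{t_1}^{t_2}\!\int_{X-2}^{X-1}(r^2+h)\,dx\,dt .
\end{equation*}
For $y\in[X-1,X-\frac12]$ the definition of $h$ gives
\begin{equation*}
\int_{X-2}^{X-1}(r^2+h)\,dx\le Ch(y).
\end{equation*}
On the same interval $\tr^2\hh\ge\delta^4/C$ for large $t$, by Lemma \ref{lem:crest}(1) and the mirror image of \eqref{eq:peakonrh}. Multiplying by $\tr^2\hh$ and integrating in $y$, we find $\int_{X-2}^{X-1}(r^2+h)\,dx\le C\delta^{-4}\mathcal N(u(t))$. Therefore
\begin{equation*}
|E_-(t_2)-E_-(t_1)|\le\mu(\{t\ge t_1\})+C\delta^{-4}\int_{t_1}^\infty\mathcal N(u(t))\,dt .
\end{equation*}
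The same estimate holds for $E_+$ with $\tilde\mu$, and $|E(t_2)-E(t_1)|\le\mu(\{t\ge t_1\})$. All these bounds tend to zero as $t_1\to\infty$. Since $\gamma$ keeps its sign and $|\gamma|\ge\delta$, the lemma follows from \eqref{eq:height}.
\end{proof}

\begin{theorem}[Peakon resolution]\label{thm:main}
Let $u$ be the entropy solution with data $u_0\in L^2(\R)\cap L^\infty(\R)$. There are an at most countable, possibly empty, family of nonzero real numbers $c_j$ with $\sum_jc_j^2\le4\|u_0\|_2^2$, and Lipschitz functions $\xi_j(t)$, each defined for large $t$, with the following properties.
\begin{enumerate}
\item[(1)] As $t\to\infty$, $\dot\xi_j(t)\to c_j$ outside a null set of times, and $|\xi_i(t)-\xi_j(t)|\to\infty$ for $i\ne j$.
\item[(2)] For every $\eps>0$,
\begin{equation}\label{eq:resolution}
\limsup_{t\to\infty}\Bigl\|u(\cdot,t)-\sum_{|c_j|>\eps}c_je^{-|\cdot-\xi_j(t)|}\Bigr\|_{L^\infty(\R)}\le\eps .
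\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Enlarge $T_\delta$ so that Lemma \ref{lem:crest}(2) applies for $t\ge T_\delta$ and $\theta_\delta(T_\delta)<\delta$. Consider a crest at a time $t\ge T_\delta$ with $|\gamma|\ge2\delta$. By Lemma \ref{lem:crest}(2) it can be continued uniquely, in both time directions, as long as the time is at least $T_\delta$ and $|\gamma|\ge\delta$. By Lemma \ref{lem:drift}, $|\gamma|$ never drops to $\delta$. The crest therefore lies on a curve of crests defined on all of $[T_\delta,\infty)$. The same lemma shows that the height of this curve converges to a limit $c\neq0$, with $|c-\gamma(t)|\le\theta_\delta(t)$.

Let $\xi_j$ run over all curves obtained in this way, for all $\delta>0$, and let $c_j$ be their limiting heights. We identify curves which eventually coincide. By local uniqueness, distinct curves are eventually disjoint, so (1) follows from Lemma \ref{lem:crest}. Since $\|e^{-|x|}\|_2=1$, Lemma \ref{lem:crest}(1) and \eqref{eq:bounds} give $\sum c_j^2\le4\|u_0\|_2^2$ for every finite subfamily. Hence the family is at most countable and the sum in \eqref{eq:resolution} is finite.

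Suppose that (2) fails. Then the difference in \eqref{eq:resolution} has modulus at least $\eps'>\eps$ at points $(y_i,t_i)$ with $t_i\to\infty$. By (1) and Lemma \ref{lem:crest}(1), this difference tends to zero at bounded distance from any $\xi_j$ with $|c_j|>\eps$. Thus
\begin{equation}\label{eq:far}
|y_i-\xi_j(t_i)|\to\infty\qquad\text{whenever }|c_j|>\eps,
\end{equation}
and $\liminf|u(y_i,t_i)|\ge\eps'$. By Lemma \ref{lem:limit}, a subsequence of $u(\cdot+y_i,t_i)$ converges to a peakon of height $c$ with $|c|\ge\eps'$. Its $v_x$ changes sign at the crest. Hence $u(\cdot,t_i)$ has a crest at bounded distance from $y_i$, with height tending to $c$.

Apply the first paragraph with $\delta=\eps/2$. For large $i$ this crest lies on a curve whose limiting height is within $\theta_\delta(t_i)$ of its present height, and so exceeds $\eps$ in modulus. There are finitely many such curves, and each is uniquely determined on $[T_\delta,\infty)$. This contradicts \eqref{eq:far}.
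\end{proof}

\begin{remark}
In particular all shocks die out, in the sense that the size of the largest jump of $u(\cdot,t)$ tends to zero. If the family is finite, the full remainder tends to zero uniformly. For general data we do not claim that the $c_j$ are distinct, nor that the remainder is small in $L^2$. For multipeakon data the latter is proved in Theorem \ref{thm:after}.
\end{remark}

\section{Multipeakons; spectral properties}\label{sec:spectrum}

For the multipeakon \eqref{eq:ansatz} we have $m=2\sum m_k\delta_{x_k}$. Let $\Psi$ solve
\begin{equation*}
\Psi_x-\Psi_{xxx}=zm\Psi,\qquad\Psi=e^x\ \text{ for }x<x_1 .
\end{equation*}
For $x>x_n$ it is a combination of $e^x$, $1$ and $e^{-x}$. We recall from \cite{LS} and \cite[Section 2]{SZ1} that the coefficient of $e^x$ is
\begin{equation}\label{eq:A}
A(z)=1+\sum_{p=1}^n(-z)^pM_p,\qquad
M_p=\sum_{i_1<\dots<i_p}m_{i_1}\cdots m_{i_p}\prod_{j=1}^{p-1}\bigl(1-e^{x_{i_j}-x_{i_{j+1}}}\bigr)^2,
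\end{equation}
and that the $M_p$ are constants of motion of \eqref{eq:ODE}. The \emph{eigenvalues} are the $n$ zeros of $A$, counted with multiplicity. Let $N^+$ and $N^-$ be the numbers of positive and negative masses. The following statement is \cite[Lemma 4.1]{SZ1} when $n=3$.

\begin{proposition}\label{prop:signature}
For every $n$, exactly $N^+$ eigenvalues have positive real part and exactly $N^-$ have negative real part.
\end{proposition}

\begin{proof}
Suppose that $A(z)=0$ with $z\in i\R$. Then $\Psi$ is bounded. The function
\begin{equation*}
W=2\operatorname{Re}(\Psi_{xx}\bar\Psi)-|\Psi_x|^2-|\Psi|^2
\end{equation*}
vanishes for $x<x_1$, and $W_x=-2(\operatorname{Re}z)\,m|\Psi|^2=0$. So $W\equiv0$, which means
\begin{equation*}
(|\Psi|^2)_{xx}=|\Psi|^2+3|\Psi_x|^2 .
\end{equation*}
Thus $|\Psi|^2$ is convex, bounded and nonconstant on $\R$, which is impossible.

Now replace each $x_k$ by $\sigma x_k$ and let $\sigma$ run from $1$ to $\infty$. The polynomial $A$ keeps degree $n$, never vanishes on $i\R$, and tends to $\prod_k(1-m_kz)$. The number of its zeros in each half-plane is therefore the same as for this product.
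\end{proof}

\section{Multipeakons; classification}\label{sec:class}

To pass through collisions we need the shockpeakons
\begin{equation}\label{eq:shock}
u=\sum_k\bigl(m_k-s_k\sgn(x-x_k)\bigr)e^{-|x-x_k|},\qquad m=2\sum_k\bigl(m_k\delta_{x_k}+s_k\delta'_{x_k}\bigr).
\end{equation}
We call the $x_k$ \emph{nodes}. Lundmark \cite{L} proved that \eqref{eq:shock}, with distinct nodes, is an entropy solution if all $s_k\ge0$ and
\begin{equation}\label{eq:shockODE}
\dot x_k=\avg u_k,\qquad\dot m_k=2s_k\avg u_k-2m_k\avg{u_x}_k,\qquad\dot s_k=-s_k\avg{u_x}_k .
\end{equation}
Here $\avg\cdot_k$ is the mean of the two one-sided limits at $x_k$. When all $s_k=0$ this system is \eqref{eq:ODE}.

\begin{lemma}\label{lem:continue}
The entropy solution with multipeakon data is of the form \eqref{eq:shock} for all $t\ge0$. It obeys \eqref{eq:shockODE} except at no more than $n-1$ collision times, at each of which the number of nodes decreases.
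\end{lemma}

\begin{proof}
System \eqref{eq:shockODE} preserves the conditions $s_k\ge0$. By uniqueness, its solution coincides with the entropy solution while it exists, so $|u|\le K$ and $|\dot x_k|\le K$. Off the nodes $u_{xx}=u$. Hence $u_x$ off the nodes, $m_k$ and $s_k$ stay bounded as long as the gaps between nodes are bounded below. At a finite maximal time $T$ the positions therefore converge, and at least two of the limits coincide. The function $u(T)\in L^2$ satisfies $u_{xx}=u$ off these limits. It is thus of the form \eqref{eq:shock} with fewer nodes, and $s_k\ge0$ by \eqref{eq:bounds}. We can now repeat the argument.
\end{proof}

\begin{theorem}\label{thm:class}
For any $n$, a solution of \eqref{eq:ODE} has a collision at a positive time if and only if
\begin{equation}\label{eq:bad}
m_i(0)>0>m_j(0)\qquad\text{for some }i<j .
\end{equation}
If \eqref{eq:bad} fails, then as $t\to\infty$ all gaps $d_k=x_{k+1}-x_k$ tend to infinity, and $m_k$ and $\dot x_k$ tend to a common limit $c_k\ne0$. Moreover $c_1<\dots<c_n$ and $A(z)=\prod_k(1-c_kz)$, so the spectrum is real and simple.
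\end{theorem}

\begin{proof}
The masses keep their signs under \eqref{eq:ODE}. The partial sums $\sigma_k=m_1+\dots+m_k$ satisfy
\begin{equation}\label{eq:sigma}
\dot\sigma_k=-2\sum_{i\le k<j}m_im_je^{x_i-x_j}.
\end{equation}
We also use the constant $M_n=\prod_km_k\prod_k(1-e^{-d_k})^2\ne0$. If the masses are bounded above in modulus, it shows that the gaps and the $|m_k|$ are bounded away from zero.

Suppose that \eqref{eq:bad} fails, so that the negative masses are the first $p$, with $0\le p\le n$. Then $\dot\sigma_p\ge0$, and $\sum|m_k|=M_1-2\sigma_p$ does not increase. The gaps are therefore bounded below, and there is no collision.

Conversely, suppose that there is no collision for $t>0$. By Lemma \ref{lem:continue} the multipeakon exists for all $t\ge0$ and is the entropy solution.

\medskip\noindent{\bf Claim I.} All gaps tend to infinity.

A characteristic starting between two nodes stays between them. Along it, \eqref{eq:slope} with $\nu=0$ gives $\frac d{dt}u_x\le-u_x^2+\frac32K^2$. If $u_x<-2K$ at some point, the slope would blow up in finite time. So $u_x\ge-2K$, and by \eqref{eq:bounds} the slopes are bounded for $t\ge1$. The masses, being half the jumps of $-u_x$, are then bounded too. Hence the gaps and the $|m_k|$ are bounded away from zero.

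If some $d_k$ stayed bounded along a sequence $t_i\to\infty$, a subsequence of $u(\cdot+x_k(t_i),t_i)$ would converge to a function whose momentum has at least two atoms. This contradicts Lemma \ref{lem:limit}.

\medskip\noindent{\bf Claim II.} $m_k\to c_k\ne0$, $\dot x_k\to c_k$ and $c_1\le\dots\le c_n$.

By Claim I, \eqref{eq:sigma} becomes
\begin{equation}\label{eq:sigma2}
\dot\sigma_k=-2m_km_{k+1}e^{-d_k}(1+o(1)),\qquad k<n .
\end{equation}
So each $\sigma_k$ is bounded and eventually monotone. Hence the masses converge, and $\int^\infty e^{-d_k}dt<\infty$. Since $\dot x_k=m_k+O(\sum_je^{-d_j})$ and the positions are ordered, the claim follows.

In particular the negative masses precede the positive ones, so \eqref{eq:bad} fails. Letting $t\to\infty$ in \eqref{eq:A} gives $A(z)=\prod(1-c_kz)$.

\medskip\noindent{\bf Claim III.} The $c_k$ are distinct.

Suppose that $c_i=\dots=c_j=c$ is a maximal block with $i<j$. The gaps adjacent to the block, if present, grow linearly. By \eqref{eq:sigma2}, $\sigma_{i-1}$ and $\sigma_j$ converge exponentially fast (here $\sigma_0=0$ and $\sigma_n=M_1$), while $\sigma_i$ and $\sigma_{j-1}$ eventually decrease. For some $\beta>0$ we therefore have
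\begin{equation*}
m_i=\sigma_i-\sigma_{i-1}\ge c-O(e^{-\beta t}),\qquad m_j=\sigma_j-\sigma_{j-1}\le c+O(e^{-\beta t}).
\end{equation*}
So $\dot x_j-\dot x_i$ is bounded above by an integrable function, contrary to Claim I.
\end{proof}

It remains to describe what emerges when collisions do occur.

\begin{theorem}\label{thm:after}
For arbitrary multipeakon data the family in Theorem \ref{thm:main} is finite, and
\begin{equation*}
\lim_{t\to\infty}\Bigl\|u(\cdot,t)-\sum_jc_je^{-|\cdot-\xi_j(t)|}\Bigr\|_{L^p(\R)}=0,\qquad1\le p\le\infty .
\end{equation*}
At most $N^+$ of the $c_j$ are positive, at most $N^-$ are negative, and $\sum_jc_j=\sum_km_k(0)$. If \eqref{eq:bad} holds, the family has at most $n-1$ members.
\end{theorem}

\begin{proof}
Call a node \emph{positive} if $s_k>0$ or $m_k>0$. By \eqref{eq:shockODE}, this property does not change between collisions. An open set contains no positive node exactly when $m$ is a nonpositive measure on it, and the latter property is preserved by distributional limits. So at a collision time each positive node is the limit of at least one positive node. The number of positive nodes therefore never exceeds $N^+$.

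By Lemma \ref{lem:crest}(1), $m(\cdot+\xi_j(t),t)\to2c_j\delta_0$ in distributions. If $c_j>0$, there is thus a positive node within distance $1$ of $\xi_j(t)$ for all large $t$. Since the $\xi_j$ separate, at most $N^+$ of the $c_j$ are positive. In the same way at most $N^-$ are negative. Each $\xi_j$ requires a node of its own, so the bound $n-1$ follows from Theorem \ref{thm:class} and Lemma \ref{lem:continue}.

By Theorem \ref{thm:main}, the remainder $R$ tends to zero in $L^\infty$. It decays at infinity and satisfies $R_{xx}=R$ off at most $2n$ points. On each complementary interval $(a,b)$ the maximum principle gives $|R|\le\|R\|_\infty(e^{a-x}+e^{x-b})$. Hence $\|R\|_1\le4n\|R\|_\infty\to0$, and the other norms follow by interpolation. Finally, conservation of $\int u\,dx$ gives $\sum c_j=\sum m_k(0)$.
\end{proof}

The symmetry $(t,m_k)\mapsto(-t,-m_k)$ of \eqref{eq:ODE} gives the version of Theorem \ref{thm:class} for negative times. Table \ref{table:1} summarizes the results for all $n$. In its middle two rows both signs are present.

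\begin{table}[ht]
\caption{Mass signature, spectrum, collisions and outgoing waves}
\label{table:1}
\centering\small
\begin{tabular}{cccc}
\hline\hline
Mass signature&Spectrum&Collisions&Waves as $t\to+\infty$\\
\hline
one sign&real, simple&none&$n$\\
$-\cdots-+\cdots+$&real, simple&only for $t<0$&$n$\\
$+\cdots+-\cdots-$&real, simple&only for $t>0$&at most $n-1$\\
two or more sign changes&$N^\pm$ in $\pm\operatorname{Re}z>0$&for $t<0$ and $t>0$&at most $n-1$\\
\hline
\end{tabular}
\end{table}

\begin{thebibliography}{99}
\small
\bibitem{CK} G. M. Coclite and K. H. Karlsen, On the well-posedness of the Degasperis--Procesi equation, \emph{J. Funct. Anal.} 233 (2006), 60--91.
\bibitem{CK2} G. M. Coclite and K. H. Karlsen, Periodic solutions of the Degasperis--Procesi equation: well-posedness and asymptotics, \emph{J. Funct. Anal.} 268 (2015), 1053--1077.
\bibitem{DHH} A. Degasperis, D. D. Holm and A. N. W. Hone, A new integrable equation with peakon solutions, \emph{Theoret. and Math. Phys.} 133 (2002), 1463--1474.
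\bibitem{DP} A. Degasperis and M. Procesi, Asymptotic integrability, in \emph{Symmetry and Perturbation Theory}, World Scientific, 1999, 23--37.
\bibitem{D} B. Dodson, Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation, \emph{Ann. PDE} 3 (2017).
\bibitem{ET} J. Eckhardt and G. Teschl, On the isospectral problem of the dispersionless Camassa--Holm equation, \emph{Adv. Math.} 235 (2013), 469--495.
\bibitem{KM} B. Khorbatly and L. Molinet, On the orbital stability of the Degasperis--Procesi antipeakon-peakon profile, arXiv:1912.10895.
\bibitem{Kr} S. N. Kruzhkov, First order quasilinear equations in several independent variables, \emph{Math. USSR-Sb.} 10 (1970), 217--243.
\bibitem{LL} Z. Lin and Y. Liu, Stability of peakons for the Degasperis--Procesi equation, \emph{Comm. Pure Appl. Math.} 62 (2009), 125--146.
\bibitem{L} H. Lundmark, Formation and dynamics of shock waves in the Degasperis--Procesi equation, \emph{J. Nonlinear Sci.} 17 (2007), 169--198.
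\bibitem{LS} H. Lundmark and J. Szmigielski, Degasperis--Procesi peakons and the discrete cubic string, \emph{Int. Math. Res. Pap.} 2005, no. 2, 53--116.
\bibitem{LYY} Z. Luo, W. Ye and Z. Yin, A sharp criterion for finite-time blow-up and global existence in the Degasperis--Procesi equation, arXiv:2611.39877.
\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, \emph{Arch. Ration. Mech. Anal.} 157 (2001), 219--254.
\bibitem{McK} H. P. McKean, Breakdown of a shallow water equation, \emph{Asian J. Math.} 2 (1998), 867--874.
\bibitem{M} L. Molinet, A rigidity result for the Holm--Staley $b$-family of equations with application to the asymptotic stability of the Degasperis--Procesi peakon, \emph{Nonlinear Anal. Real World Appl.} 50 (2019), 675--705.
\bibitem{SZ1} J. Szmigielski and L. Zhou, Peakon-antipeakon interactions in the Degasperis--Procesi equation, arXiv:1301.0171.
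\bibitem{SZ2} J. Szmigielski and L. Zhou, Shock creation and Painlev\'e property of colliding peakons in the Degasperis--Procesi equation, arXiv:1302.1377.
\bibitem{T} T. Tao, Two remarks on the generalised Korteweg--de Vries equation, \emph{Discrete Contin. Dyn. Syst.} 18 (2007), 1--14.
\bibitem{ZWF} X. Zhou, Z. Wang and E. Fan, Soliton resolution and asymptotic stability of $N$-solitons to the Degasperis--Procesi equation on the line, arXiv:2212.01765.
\end{thebibliography}

\end{document}
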